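\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title[Locally elliptic actions in dimension $2$]{Locally elliptic actions on $2$-dimensional $\CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group of elliptic isometries of a complete, locally compact, $2$-dimensional $\CAT(0)$ space has a global fixed point. The same holds for complete $\sigma$-compact $\CAT(0)$ spaces of dimension $2$, and for $2$-complexes with an arbitrary complete $\CAT(0)$ metric. Nothing is assumed about orders of elements, angles, or shapes of cells. If a finitely generated group fixes no point of such a space or of its boundary, we find an element of positive translation length. The proof constructs flats in an ultrapower, and then uses a rigidity theorem that needs compactness near only one point.
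\end{abstract}

\maketitle

\section{Introduction}

An isometric action is \emph{locally elliptic} if each element of the group fixes a point. For a finitely generated group acting on a tree, this forces a global fixed point \cite[I.6.5]{Ser}. In $\R^4$ it does not \cite[Counterexample~1.10]{Bas}. We study the following problem.

\begin{center}
\textbf{Question.} \emph{On which $2$-dimensional $\CAT(0)$ spaces does every locally elliptic\\ action of a finitely generated group have a global fixed point?}
\end{center}

Norin, Osajda and Przytycki \cite[Thm~1.1]{NOP} obtained a fixed point for simplicial actions on complete $\CAT(0)$ triangle complexes with a piecewise smooth metric and finitely many shapes at each vertex. They need one of three further hypotheses: elliptic elements have finite order, the complex is locally finite, or its angles are rational. They expected these hypotheses to be superfluous, and named the existence of periodic billiard trajectories as an obstacle (on that problem, see the recent preprint \cite{For}). Buildings of types $\widetilde A_2$ and $\widetilde C_2$ are treated in \cite{SST}, and other classes of complexes in \cite{HO}.

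For spaces without a cell structure, the known results restrict the group or the action. On a complete finite-dimensional $\CAT(0)$ space, a finitely generated torsion group has a fixed point if it has subexponential growth \cite{IK} or bounded exponent \cite{HIJKW}. Schillewaert \cite{Sch} proved the same for locally elliptic actions satisfying a uniform estimate $d(x,\mathrm{Fix}(g))\leq C\,d(x,gx)$. Such an estimate excludes rotations through arbitrarily small angles, and these are the main difficulty here. As far as we know, the Question was open for locally compact spaces, even for torsion groups.

\medskip

We now describe our setting. \emph{Dimension} means geometric dimension, which is the supremum of the covering dimensions of compact subsets \cite[Thm~A]{Kle}. The \emph{translation length} of an isometry $g$ is $\lim_k d(x,g^kx)/k$. We impose one condition on the space $X$.
\begin{description}
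\item[(LC)] Each $2$-dimensional closed convex subset $Y\subset X$ has at least one point with a compact neighbourhood in $Y$.
\end{description}

\begin{thm}\label{thm:main}
Let $X$ be a complete $\CAT(0)$ space of dimension at most $2$ satisfying \emph{(LC)}. Let $G$ be a finitely generated group of isometries of $X$ with no global fixed point.
\begin{enumerate}[(i)]
\item Some element of $G$ has no fixed point in $X$.
\item If $G$ fixes no point of $\partial X$, then some element of $G$ has positive translation length.
\end{enumerate}
\end{thm}

A parabolic isometry of the hyperbolic plane shows that the hypothesis in (ii) is needed.

By a \emph{$2$-complex} we mean just a space with closed subsets $X^0\subset X^1\subset X^2=X$ such that $X^0$ is discrete and $X^k-X^{k-1}$ is locally homeomorphic to $\R^k$ for $k=1,2$. The triangle complexes of \cite{NOP} are examples.

\begin{cor}\label{cor:classes}
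Both conclusions of Theorem~\ref{thm:main} hold if $X$ is a complete $\CAT(0)$ space that is
\begin{enumerate}[(a)]
\item locally compact or $\sigma$-compact, and of dimension at most $2$, or
\item a $2$-complex.
\end{enumerate}
\end{cor}

\begin{proof}
In case (a), condition (LC) is obvious or follows from Baire's theorem. In case (b), a compact subset of $X$ is a countable union of compact sets that embed in the plane, so $X$ has dimension at most $2$. Given a nonempty closed $Y\subset X$, take the least $k$ with $Y\subset X^k$. Each point of $Y$ outside $X^{k-1}$ has a compact neighbourhood in $Y$.
\end{proof}

Case (b) contains \cite[Thm~1.1]{NOP} with its three alternative hypotheses removed. It also dispenses with smoothness, with finiteness of shapes, and with the action being cellular. Case (a) involves no cells at all.

\begin{cor}
Let $X$ be as in Theorem~\ref{thm:main}. Each locally elliptic group of isometries of $X$ fixes a point of $X\cup\partial X$. Each finitely generated torsion group of isometries fixes a point of $X$.
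\end{cor}

\begin{proof}
Isometries of finite order are elliptic, which gives the second assertion. For the first, the fixed sets of finitely generated subgroups form a filtering family of nonempty closed convex sets. By \cite[Thm~1.1]{CL}, these sets or their boundaries have a common point.
\end{proof}

We make no claim about spaces that fail (LC), or about the conjecture on torsion groups \cite[Conj~1.5]{NOP} in dimensions above $2$.

Condition (LC) enters only through the next result. A \emph{flat} is an isometrically embedded Euclidean plane.

\begin{thm}\label{thm:rigid}
Let $Z$ be a convex subset of a complete $2$-dimensional $\CAT(0)$ space, such that any two points of $Z$ lie in a flat contained in $Z$. Let $U$ be a nonempty open subset of $Z$ with compact closure. If $Z$ is not a flat, then there is a point $p\in U$ with a neighbourhood in $Z$ isometric to a Euclidean disc, and a finite nonempty set $\Theta$ of directions of this disc at $p$, such that
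\[
\angle_p(gp,\Theta)=\angle_p(g^{-1}p,\Theta)
\]
for each isometry $g$ of $Z$ with $gp\neq p$.
\end{thm}

If $Z$ is complete and locally compact everywhere, then it is a Euclidean building, by a theorem of Kleiner proved in \cite[Cor~1.7]{BL}. Some compactness is needed for this, see \cite[\S3]{Kra}. Theorem~\ref{thm:rigid} recovers the part of the building structure that we use from compactness near one point.

\medskip

\noindent\textbf{Idea of proof of Theorem~\ref{thm:main}.}
A group fixing a point at infinity is handled by a version of Serre's lemma. Suppose then that $G$ fixes no point of $X\cup\partial X$ and that all translation lengths vanish. As in \cite{IK,HIJKW,Sch}, we start from Izeki's theorem on the drift of random walks. It produces elements $w$ whose orbits initially look straight. Such an orbit must eventually turn, so the powers of $w$ rotate points at infinity through all intermediate angles. In an ultrapower of $X$ this gives flat half-planes, then flats, and finally a flat through any two points of an invariant convex set. By Theorem~\ref{thm:rigid}, only finitely many directions can then be reached by these rotations, which is a contradiction.

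\medskip

\noindent\textbf{Organisation.}
Section~\ref{sec:prelim} collects facts about dimension $2$ and ultrapowers. Section~\ref{sec:infinity} treats groups with a fixed point at infinity. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:rigid} and a proposition on flats. The proposition is proved in Section~\ref{sec:flats}, and Theorem~\ref{thm:rigid} in Section~\ref{sec:rigid}.

\section{Links and ultrapowers}\label{sec:prelim}

Throughout, $X$ is a complete $\CAT(0)$ space of dimension at most $2$ with a basepoint $o$. Our general reference is \cite{BH}.

The \emph{link} $\Sigma_y$ is the completed space of directions at $y$. A direction is \emph{realised} if a geodesic issues in it, and such directions are dense. In the angle $\angle_y(\cdot,\cdot)$ we allow directions, points, and points at infinity. The boundary $\partial X$ carries the angular metric $\angle=\sup_y\angle_y$.

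Each link, and also $\partial X$, is a complete $\CAT(1)$ space of dimension at most $1$ (for $\partial X$ see \cite[Prop~2.1]{CL}). Such a space is locally an $\R$-tree. Two geodesics issuing from one point either share an initial segment, in which case they have the same \emph{germ}, or together form a local geodesic. A \emph{branch point} is a point with at least three germs. Local geodesics of length at most $\pi$ are geodesics. Embedded loops have length at least $2\pi$, and we call those of length $2\pi$ \emph{circles}. Points at distance $\pi$ are \emph{antipodes}. These facts imply the following.
\begin{description}
\item[(T1)] A triangle of perimeter $<2\pi$ is a tripod.
\item[(T2)] Let $u$ be an interior point of a local geodesic, and let $v$ be at distance $<\pi$ from $u$. Along at least one of the two halves starting at $u$, the distance from $v$ grows at unit speed until it reaches $\pi$ or that half ends. In particular, each point has an antipode on each circle.
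\end{description}
By (T2), a segment ending in a flat can be extended by a ray in that flat.

Let $\rho_\xi$ be the ray from $o$ to $\xi\in\partial X$, and $b_\xi$ its Busemann function, with $b_\xi(o)=0$. We recall that
\begin{equation}\label{eq:slope}
\lim_{t\to\infty} b_\xi(\rho_\eta(t))/t=-\cos\angle(\xi,\eta).
\end{equation}
For the rays $\rho,\rho'$ from $y$ to $\xi,\eta$, the ratio $d(\rho(t),\rho'(t))/2t$ is nondecreasing, with
\begin{equation}\label{eq:angles}
\inf_t \frac{d(\rho(t),\rho'(t))}{2t}=\sin\frac{\angle_y(\xi,\eta)}2,\qquad
\sup_t \frac{d(\rho(t),\rho'(t))}{2t}=\sin\frac{\angle(\xi,\eta)}2 .
\end{equation}
Along a geodesic leaving $y$ in direction $u$, the functions $d(\cdot,q)$, for $q\neq y$, and $b_\xi$ have initial derivatives $-\cos\angle_y(u,q)$ and $-\cos\angle_y(u,\xi)$. Apply this to the midpoints of $[y,s^{\pm1}y]$, where $s$ is an isometry moving $y$. It follows that the initial derivative of $x\mapsto d(x,sx)$ is at most
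\begin{equation}\label{eq:var}
-\cos\angle_y(u,sy)-\cos\angle_y(u,s^{-1}y).
\end{equation}
A continuous convex function with a nonempty bounded sublevel set attains its minimum.

\medskip

Fix a nonprincipal ultrafilter $\omega$, and let $W$ be the ultrapower of $X$. Its points are classes $[x_n]$ of bounded sequences. It is a complete $\CAT(0)$ space containing $X$, with $\dim W=\dim X$ (see \cite[\S2.1]{CL} or \cite[Prop~6]{IK}). Isometries of $X$ extend to $W$.

For $\xi_n\in\partial X$, the ultralimit of the rays $\rho_{\xi_n}$ is a ray in $W$, whose endpoint we denote by $[\xi_n]$. For $L\subset\partial X$ we put
\[
L^\omega=\{[\xi_n]:\xi_n\in L\}\subset\partial W .
\]
Convexity of $t\mapsto d(z,\rho_\xi(t))^2-t^2$ gives $0\leq d(z,\rho_\xi(t))-t-b_\xi(z)\leq d(o,z)^2/2t$. Hence $b_{[\xi_n]}([z_n])=\lim_\omega b_{\xi_n}(z_n)$.

The following standard diagonal argument is our substitute for compactness.

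\begin{lem}\label{lem:diag}
For $i\in\mathbb N$, let $(x_i^k)_k$ be a bounded sequence in $W$. After passing to a subsequence in $k$, there are $x_i\in W$ with $d(x_i,x_j)=\lim_k d(x_i^k,x_j^k)$ for all $i,j$, and with the following properties.
\begin{itemize}
\item If $x_i^k=x$ for all $k$, then $x_i=x$.
\item If a subfamily lists the points with rational parameter on the ray from a fixed $y\in W$ to $\xi^k\in L^\omega$, then the corresponding $x_i$ list those on the ray from $y$ to a point of $L^\omega$.
\end{itemize}
\end{lem}

\begin{proof}
Include the constant sequence $o$, and pass to a subsequence along which all the distances converge. Choose representatives $x_i^k=[x_{i,n}^k]$. For constant sequences take them independent of $k$, and for rays take them on rays of $X$ ending in $L$. Let $k(n)$ be the largest $k\leq n$ such that $|d(x^k_{i,n},x^k_{j,n})-d(x_i^k,x_j^k)|<1/k$ for all $i,j\leq k$. This is defined for $\omega$-almost all $n$, and $\lim_\omega k(n)=\infty$. Put $x_i=[x_{i,n}^{k(n)}]$.
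\end{proof}

We call the resulting points and rays \emph{diagonal limits}. By \eqref{eq:angles}, upper bounds on $\angle$ and lower bounds on $\angle_y$ pass to diagonal limits of rays from $y$. In particular, $L^\omega$ is closed in $(\partial W,\angle)$.

\section{A fixed point at infinity}\label{sec:infinity}

The following analogue of Serre's lemma does not require (LC).

\begin{prop}\label{prop:serre}
Let $S=S^{-1}$ be a finite set of isometries of $X$ fixing $\xi\in\partial X$. If each element of $E=S\cup S^2$ has a fixed point in $X$, then $S$ has a common fixed point in $X$.
\end{prop}

\begin{proof}
For $g\in E$ choose a fixed point $p_g$. Note that $g$ preserves $b_\xi$. The function
\[
f_g(x)=d(x,p_g)+b_\xi(x)-b_\xi(p_g)
\]
is convex, nonnegative and $2$-Lipschitz. Put $\delta(x)=\max_{s\in S}d(x,sx)$. None of $\delta,f_g$ increases along a ray to $\xi$. Set $\lambda=\frac1{10}$, $\kappa=\frac1{4|E|}$ and $\eps=\kappa(1-\cos\lambda)$. Let $y$ minimise the convex function
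\[
\Psi(x)=\delta(x)+\kappa\sum_{g\in E}f_g(x)+\eps\, d(x,o).
\]
Suppose for a contradiction that $\delta(y)>0$.

\smallskip
\noindent\textbf{Step 1.} \emph{If $g\in E$ moves $y$, then $\angle_y(gy,g^{-1}y)\leq\lambda$.}
\smallskip

Let $\theta=\angle_y(p_g,\xi)$. The initial derivative of $\Psi$ along the ray from $y$ to $\xi$ is at most $\eps-\kappa(1+\cos\theta)$. Thus $\theta\geq\pi-\lambda$.

The points $y,g^{\pm1}y$ have the same distance from $p_g$ and the same value of $b_\xi$. Hence $\angle_y(g^{\pm1}y,p_g)<\frac\pi2$ and $\angle_y(g^{\pm1}y,\xi)\leq\frac\pi2$. In particular $\theta<\pi$. By (T1), the directions of $g^{\pm1}y$ are both within $\frac\pi2-\frac\theta2\leq\frac\lambda2$ of the midpoint between the directions of $p_g$ and $\xi$.

\smallskip
\noindent\textbf{Step 2.} \emph{If $s,t\in S$ move $y$, then $\gamma=\angle_y(sy,ty)<\frac{3\pi}4$.}
\smallskip

By Step~1, the angle $\gamma'=\angle_y(s^{-1}y,t^{-1}y)$ is at least $\gamma-2\lambda$. Let $g=st^{-1}$. If $gy=y$, then $\gamma'=0$ and we are done. Otherwise the triangle $y,sy,gy$ has angle $\gamma'$ at $sy$, so $\angle_y(sy,gy)\leq\pi-\gamma'$. Likewise $\angle_y(ty,g^{-1}y)\leq\pi-\gamma'$. Step~1 for $g$ now gives $\gamma\leq2(\pi-\gamma')+\lambda$. Therefore $3\gamma\leq2\pi+5\lambda<\frac{9\pi}4$.

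\smallskip

Let $V\subset\Sigma_y$ be the set of directions of the points $sy\neq y$, for $s\in S$. The geodesics from the direction of $\xi$ to the points of $V$ have length at most $\frac\pi2$ and form a tree. By Step~2 and (T1), the diameter of $V$ in this tree is less than $\frac{3\pi}4$. So some realised direction is within $\frac{3\pi}8$ of all of $V$. By \eqref{eq:var}, the derivative of $\Psi$ in that direction is at most $-2\cos\frac{3\pi}8+\frac12+\eps<0$. This contradicts the choice of $y$.
\end{proof}

\section{No fixed point at infinity}\label{sec:proof}

An action is \emph{minimal} if it has no proper nonempty closed convex invariant subset. Following Eberlein (see \cite{CE}), we call $\xi,\eta\in\partial X$ \emph{dual} if there are $w_n\in G$ with $w_no\to\xi$ and $w_n^{-1}o\to\eta$ in the cone topology. This does not depend on $o$, and we allow $\xi=\eta$.

\begin{prop}\label{prop:flats}
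Let $G$ be a finitely generated group acting minimally on $X$, with no fixed point in $X\cup\partial X$, and with all translation lengths zero. Then $\dim X=2$, and there are $G$-invariant sets $L\subset\partial X$ and $Z\subset W$ such that
\begin{enumerate}[(1)]
\item any two points of $L$ are dual,
\item any two points of $Z$ lie in a flat $F\subset Z$ with $\partial F\subset L^\omega$, and
\item $X$ is contained in the closure of $Z$.
\end{enumerate}
\end{prop}

We prove this in Section~\ref{sec:flats}. We also need an elementary observation.

\begin{lem}\label{lem:euclid}
A group of isometries of a Euclidean space of dimension at most $2$, with all translation lengths zero, has a fixed point.
\end{lem}

\begin{proof}
There are no nontrivial translations in the group. The commutator of two nontrivial plane rotations with distinct centres is such a translation. So the orientation-preserving subgroup fixes a point, and the group has a finite orbit.
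\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from part (ii) and Proposition~\ref{prop:serre}. To prove (ii), suppose that all translation lengths vanish. Since $G$ fixes no point at infinity, it acts minimally on a nonempty closed convex subset \cite[Prop~1.8]{CL}. Replace $X$ by this subset, and take $L,Z$ from Proposition~\ref{prop:flats}. By (2), the set $Z$ is convex. By Lemma~\ref{lem:euclid} it is not a flat, because $G$ has unbounded orbits.

By (LC), some closed ball of positive radius in $X$ is compact. The corresponding open ball of $W$ is then contained in $X$. By (3), it meets $Z$ in a nonempty set $U$. Let $p\in U$ and $\Theta$ be given by Theorem~\ref{thm:rigid}. By (3) again, $X$, $Z$ and $W$ all coincide with a Euclidean disc near $p$.

Let $\xi,\eta\in L$, and choose $w_n\in G$ with $w_np\to\xi$ and $w_n^{-1}p\to\eta$. Theorem~\ref{thm:rigid} gives in the limit $\angle_p(\xi,\Theta)=\angle_p(\eta,\Theta)$. Thus the rays from $p$ to $L$ leave $p$ along only finitely many radii of the disc. The same then holds for the rays from $p$ to $L^\omega$. But by (2), the point $p$ lies in a flat whose entire boundary is in $L^\omega$. This is a contradiction.
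\end{proof}

\section{Constructing flats}\label{sec:flats}

In this section $G$ and $X$ are as in Proposition~\ref{prop:flats}. Let $(R_n)$ be the simple random walk on $G$ for a finite symmetric generating set. Almost surely $d(o,R_no)/n$ tends to a constant $\ell$, the \emph{drift}. We use the following two results, stated for a complete $\CAT(0)$ space of finite dimension.

\begin{thm}[{\cite[Thm~A]{Ize}}]\label{thm:izeki}
If $\ell=0$ and $G$ fixes no point of $\partial X$, then $G$ preserves a convex subset isometric to a Euclidean space, possibly a point.
\end{thm}

\begin{thm}[{\cite[Thm~2.1]{KM}}]\label{thm:KM}
If $\ell>0$, then almost surely there is $\xi\in\partial X$ with $d(R_no,\rho_\xi(\ell n))/n\to0$.
\end{thm}

The next proof uses that products of independent blocks of the walk are nearly straight. This idea appears in \cite[Lem~3.2]{HIJKW} and \cite[\S3]{Sch}.

\begin{lem}\label{lem:dual}
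There is a $G$-invariant set $L\subset\partial X$ that contains a pair of antipodes, and in which any two points are dual.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:izeki} and Lemma~\ref{lem:euclid}, we have $\ell>0$. Take independent copies $A^1_n,A^2_n,C_n$ of the walk. Each of $A^i_nC_n$, $C_n(A^i_n)^{-1}$ and $(A^1_n)^{-1}A^2_n$ has the law of $R_{2n}$. So along a subsequence, almost surely each of them moves $o$ by $2\ell n+o(n)$. Fix such a sample for which also $d(o,C_no)/n\to\ell$, and for which $A^1_n,A^2_n$ satisfy Theorem~\ref{thm:KM}, with limit points $\xi^1,\xi^2$. By \eqref{eq:angles} we have $\angle(\xi^1,\xi^2)=\pi$.

For $i,j\in\{1,2\}$ put $w_n=A^i_nC_n(A^j_n)^{-1}$. Consider the broken geodesic with vertices $o,\ A^i_no,\ A^i_nC_no,\ w_no$, rescaled by $1/n$. Any ultralimit of these paths is a local geodesic, hence a geodesic. So the comparison angle at $o$ between $A^i_no$ and $w_no$ tends to $0$, and $w_no\to\xi^i$. Reading the path backwards gives $w_n^{-1}o\to\xi^j$.

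For $g,h\in G$, the elements $gw_nh^{-1}$ show that $g\xi^i$ and $h\xi^j$ are dual. We take $L=G\xi^1\cup G\xi^2$.
\end{proof}

Let $M=L^\omega$. It is a closed $G$-invariant subset of $\partial W$ containing a pair of antipodes.

\begin{lem}\label{lem:far}
For each $m\in M$ there is $\zeta\in M$ with $\angle(m,\zeta)>\frac\pi2$.
\end{lem}

\begin{proof}
Otherwise $Gm$ has diameter at most $\frac\pi2$, and by (T1) it has radius less than $\frac\pi2$. Its circumcentre \cite[II.2.7]{BH} is a point of $\partial W$ fixed by $G$. Each generator has bounded displacement on a ray to this point. Approximating the points of this ray, we find an unbounded subset of $X$ on which the generators have bounded displacement. Such an action is called evanescent, and in finite dimension it has a fixed point in $X\cup\partial X$ \cite[Prop~1.8]{CL}. This contradicts our hypotheses.
\end{proof}

The next lemma is the main use of the vanishing of translation lengths. Its form resembles the $\pi$-convergence theorem of \cite{PS}.

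\begin{lem}\label{lem:rotate}
Let $\xi,\eta\in M$ with $\angle(\xi,\eta)=\pi-s$, and let $s<\alpha<\frac\pi2$. Then there is $\zeta\in M$ with $\angle(\xi,\zeta)\leq\alpha$ and $\angle(\zeta,\eta)\leq\pi-\alpha$.
\end{lem}

\begin{proof}
Write $\xi=[\xi_n]$ and $\eta=[\eta_n]$, with $\xi_n,\eta_n\in L$. By duality, there is $w_n\in G$ with $l_n=d(o,w_no)\geq n$ such that up to time $n$ the segments $[o,w_no]$ and $[o,w_n^{-1}o]$ stay within $1/n$ of $\rho_{\xi_n}$ and $\rho_{\eta_n}$. Their ultralimits are $\rho_\xi$ and $\rho_\eta$.

By \eqref{eq:slope}, we have $b_\xi(\rho_\eta(t))>t\cos\alpha$ for some $t>0$. Convexity then gives $b_{\xi_n}(w_n^{-1}o)>l_n\cos\alpha$ for $\omega$-almost all $n$. Fix such an $n$ and put $B_k=b_{\xi_n}(w_n^{-k}o)$. Thus $B_1-B_0>l_n\cos\alpha>0$. Since $w_n$ has translation length zero, $B_k/k\to0$. So there is $k\geq1$ with
\[
B_k-B_{k-1}>l_n\cos\alpha\geq B_{k+1}-B_k .
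\]
Let $\zeta_n=w_n^k\xi_n\in L$. Then $b_{\zeta_n}(z)=b_{\xi_n}(w_n^{-k}z)-B_k$, and hence
\[
b_{\zeta_n}(w_no)<-l_n\cos\alpha,\qquad b_{\zeta_n}(w_n^{-1}o)\leq l_n\cos\alpha .
\]
Put $\zeta=[\zeta_n]$. Using convexity and passing to the ultralimit, we get
\[
b_\zeta(\rho_\xi(t))\leq-t\cos\alpha,\qquad b_\zeta(\rho_\eta(t))\leq t\cos\alpha
\]
for all $t\geq0$. Now apply \eqref{eq:slope}.
\end{proof}

\begin{lem}\label{lem:limit}
Let $\xi,\eta\in M$ be antipodes, and let $\angle(\xi_k,\xi)\to0$. Let $\sigma_k$ be a geodesic from $\xi_k$ to $\eta$, with midpoint $m_k$, lying within $s_k$ of $M$, where $s_k\to0$. Then $\xi$ and $\eta$ are joined by a geodesic contained in $M$. Given $y\in W$ and $m\in M$, we can arrange that its midpoint $m'$ satisfies $\angle_y(m,m')\geq\liminf_k\angle_y(m,m_k)$.
\end{lem}

\begin{proof}
Parametrise $\sigma_k$ by $[0,\pi]$ with constant speed. For $q\in\pi\mathbb Q\cap[0,\pi]$ choose $\mu_k(q)\in M$ within $s_k+1/k$ of $\sigma_k(q)$. Take diagonal limits of the rays from $y$ to these points, together with the constant rays to $\xi,\eta,m$. We get $\mu(q)\in M$ with $\mu(0)=\xi$, $\mu(\pi)=\eta$, and $\angle(\mu(q),\mu(q'))\leq|q-q'|$. Since $M$ is closed, $\mu$ extends to a geodesic in $M$. The lower bound on $\angle_y$ passes to the limit.
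\end{proof}

\begin{lem}\label{lem:geodesic}
Any $\xi,\eta\in M$ with $\angle(\xi,\eta)=\pi-s$ are joined by a geodesic lying within $s$ of $M$. In particular, antipodes in $M$ are joined by a geodesic in $M$.
\end{lem}

\begin{proof}
Suppose first that $s>0$, and let $a\in[\xi,\eta]$. By symmetry we may assume $\alpha=\angle(\xi,a)<\frac\pi2$. If $\alpha\leq s$, then $a$ is within $s$ of $\xi$. Otherwise take $\zeta$ from Lemma~\ref{lem:rotate}. By (T1), the points $\xi,\eta,\zeta$ span a tripod. Its centre lies in $[\xi,a]$, because $\angle(\xi,\zeta)\leq\alpha$. Thus
\[
\angle(\zeta,a)=\angle(\zeta,\eta)-\angle(a,\eta)\leq(\pi-\alpha)-(\pi-s-\alpha)=s .
\]
If $s=0$, then Lemma~\ref{lem:rotate} gives $\xi_k\in M$ with $\angle(\xi,\xi_k)=\frac1k$ and $\angle(\xi_k,\eta)=\pi-\frac1k$. Apply the first case and Lemma~\ref{lem:limit}.
\end{proof}

Antipodes need not be the ends of a line. To find a line, we minimise a maximum of Busemann functions, as in \cite[Prop~2.1]{Lee}.

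\begin{lem}\label{lem:line}
Some line in $W$ has both ends in $M$.
\end{lem}

\begin{proof}
Let $\sigma\subset M$ be a geodesic of length $\pi$. Apply Lemma~\ref{lem:far} to its midpoint. By (T2), the resulting $\zeta\in M$ has an antipode $a$ in the interior of $\sigma$. Let $a_-,a_+\in\sigma$ be on the two sides of $a$, at a small distance $\beta\in(0,\frac\pi4)$. Put $f=\max\{b_\zeta,b_{a_-},b_{a_+}\}$.

We claim that $\{f\leq0\}$ is bounded. Otherwise it contains arbitrarily long segments starting at $o$. Take their diagonal limit, together with the constant rays $\rho_\zeta,\rho_{a_\pm}$. This is a ray on which $f\leq0$. By \eqref{eq:slope}, its endpoint $\mu$ is within $\frac\pi2$ of $\zeta$ and of $a_\pm$. By (T1) we have $\angle(\mu,a)\leq\frac\pi2-\beta$. Hence $\angle(\zeta,a)<\pi$, a contradiction.

So $f$ attains its minimum at some $y\in W$. Let $v,v_\pm\in\Sigma_y$ be the directions of $\zeta,a_\pm$. The arc $[a_-,a_+]$ projects to a path of length less than $\pi$ in $\Sigma_y$, and such a path covers the geodesic $[v_-,v_+]$. If this geodesic contains an antipode of $v$, we obtain the required line through $y$.

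Otherwise, let $u$ be a point of $[v_-,v_+]$ closest to $v$. The paths $[v,u]\cup[u,v_\pm]$ are local geodesics that reach no antipode of $v$, so they have length less than $\pi$. Thus $v,v_-,v_+$ span a tripod of diameter less than $\pi$. Some realised direction is then at distance less than $\frac\pi2$ from all three. The function $f$ decreases in that direction, a contradiction.
\end{proof}

An \emph{$M$-flat} or \emph{$M$-half-plane} is a flat or a flat half-plane in $W$ whose boundary at infinity lies in $M$.

Suppose that a line $c$ has ends $\xi,\eta$, joined by a geodesic $\sigma\subset M$ with midpoint $m$. For each $y\in c$ the angles $\angle_y(\xi,m)$ and $\angle_y(m,\eta)$ are at most $\frac\pi2$ and sum to at least $\pi$, so both equal $\frac\pi2$. By \cite[II.9.9]{BH}, the rays from $y$ to $\xi$ and $m$ span a flat quadrant. As $y\to\eta$, these quadrants exhaust an $M$-half-plane bounded by $c$, with boundary at infinity $\sigma$.

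\begin{lem}\label{lem:flat}
Let $c$ be a line through $y$ with ends $\xi,\eta\in M$. Suppose that $y$ lies in an $M$-half-plane $P$, and that $\xi$ is an interior point of the arc $\partial P$. Then $c$ lies in an $M$-flat.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:geodesic}, the line $c$ bounds an $M$-half-plane $H$. Let $m$ be the midpoint of the arc $\partial H$. The arc $\partial P$ projects isometrically to $\Sigma_y$. So by (T2) there are $\xi_k\in\partial P$, at distance $\eps_k>0$ from $\xi$, with $\eps_k\to0$ and $\angle_y(\xi_k,m)=\frac\pi2+\eps_k$. The directions of $\xi_k,\xi,m,\eta$ lie in this order on a local geodesic in $\Sigma_y$.

Let $\sigma_k$ be the geodesic from $\xi_k$ to $\eta$ given by Lemma~\ref{lem:geodesic}. It lies within $\eps_k$ of $M$. Its midpoint $m_k$ is within $\frac\pi2$ of both $\xi_k$ and $\eta$. In particular $\angle_y(m,m_k)>0$. We claim that
\[
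\angle_y(m,m_k)\geq\pi-\eps_k .
\]
Otherwise, in $\Sigma_y$ both triangles $m\,m_k\,\xi_k$ and $m\,m_k\,\eta$ are tripods, by (T1). The germ at $m$ towards $m_k$ differs from the germ towards $\xi_k$ or from the germ towards $\eta$. The corresponding tripod has centre $m$. Then $\angle_y(m_k,\xi_k)$ or $\angle_y(m_k,\eta)$ exceeds $\frac\pi2$, which is impossible.

By the claim and Lemma~\ref{lem:limit}, the line $c$ bounds an $M$-half-plane $H'$ such that the midpoint $m'$ of $\partial H'$ satisfies $\angle_y(m,m')=\pi$. The parallel set of $c$ splits as $\R\times T$ \cite[II.2.14]{BH}. The half-planes $H,H'$ correspond to two rays of $T$ that form a line. Hence $H\cup H'$ is an $M$-flat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flats}]
Lemma~\ref{lem:dual} gives (1). Let $Z$ be the union of all $M$-flats. It is $G$-invariant.

We first show that $Z$ is nonempty. By Lemmas~\ref{lem:line} and~\ref{lem:geodesic}, there is an $M$-half-plane $P$. Let $m$ be the midpoint of $\partial P$, and take $\zeta$ from Lemma~\ref{lem:far}. For $y$ far along a ray to $m$ in $P$, we have $\angle_y(m,\zeta)>\frac\pi2$ \cite[II.9.8]{BH}. By (T2), some interior point $\xi$ of $\partial P$ satisfies $\angle_y(\xi,\zeta)=\pi$. Lemma~\ref{lem:flat} now provides an $M$-flat.

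Next, let distinct points $x,y$ lie in $M$-flats $F_x,F_y$. Extend $[x,y]$ to a line by rays in $F_x$ and $F_y$. By Lemma~\ref{lem:flat}, applied with a suitable half-plane of $F_y$, this line lies in an $M$-flat. This proves (2). Since $W$ contains a flat, $\dim X=2$.

Finally, the distance to the closure $\overline Z$ is a continuous, convex, $G$-invariant function on $X$. By minimality it is a constant $h$. Suppose that $h>0$. Distinct $x,x'\in X$ and their projections $z,z'$ to $\overline Z$ then satisfy $\angle_x(x',z)\geq\frac\pi2$ and $\angle_{x'}(x,z')\geq\frac\pi2$, since the distance to $\overline Z$ cannot decrease along $[x,x']$. In particular $z\neq z'$. The angles of the quadrilateral $xx'z'z$ at $z,z'$ are also at least $\frac\pi2$. By \cite[II.2.11]{BH}, all four angles equal $\frac\pi2$.

Thus the direction of $z$ at $x$ is at distance exactly $\frac\pi2$ from every point of the link of $x$ in $X$. By (T2), that link contains no nontrivial geodesic. As this holds for every $x$, we get $\dim X\leq1$, a contradiction. This proves (3).
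\end{proof}

\section{Walls have finitely many directions}\label{sec:rigid}

Here we prove Theorem~\ref{thm:rigid}. All flats and links are taken in $Z$, and we assume that $Z$ is not a flat. For a flat $A$ through $y$, its directions form a circle $\Sigma_yA\subset\Sigma_y$.

We first find a Euclidean disc that is open in $Z$, and use it to show that all links are buildings. Then we show that branching propagates along lines, and finally we bound the angles between these lines. The passage from links to lines of branching is modelled on the polyhedral case \cite[\S6]{BB}.

\begin{lem}\label{lem:overlap}
Let $A,A'$ be flats.
\begin{enumerate}[(a)]
\item If the closed disc of radius $r>0$ about $z$ in $A$ lies within $r$ of $A'$, then $z\in A'$.
\item Let $y\in A\cap A'$, and let $J$ be a compact subset of the interior of $\Sigma_yA\cap\Sigma_yA'$ in $\Sigma_yA$. Then $A'$ contains all points of $A$ sufficiently close to $y$ whose directions lie in $J$.
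\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose $z\notin A'$, and let $q$ be its projection to $A'$. Extend $[q,z]$ by a ray in $A$. All points of this ray project to $q$. So the point at distance $r$ from $z$ is further than $r$ from $A'$.

(b) Along each ray of $A$ from $y$ with direction in $\Sigma_yA'$, we have $d(z,A')=o(d(y,z))$ as $z\to y$. This is uniform in the direction, since $d(\cdot,A')$ is $1$-Lipschitz. Apply (a) with $r$ a small fixed multiple of $d(y,z)$.
\end{proof}

\begin{lem}\label{lem:disc}
Some open ball $D$ of $Z$, contained in $U$, is isometric to a Euclidean disc. Each flat meeting $D$ contains $D$.
\end{lem}

\begin{proof}
Choose a ball $B(y,3r)\subset U$. Consider all closed discs of radius $r$ in flats, with centres in $B(y,r)$. They form a totally bounded family for the Hausdorff distance. By Lemma~\ref{lem:overlap}(a), finitely many flats cover $B(y,r)$. Flats are closed, so one of them contains an open ball $D\subset B(y,r)$. The intersection of any flat with $D$ is open and closed in $D$.
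\end{proof}

Let $p$ be the centre of $D$, and let $r$ now denote its radius. Every point of $Z$ lies in a flat containing $D$.

\begin{thm}[{\cite[Thms~1.6 and~1.1]{BL}}]\label{thm:BL}
Let $\Sigma$ be a complete $1$-dimensional $\CAT(1)$ space with a pair of antipodes, in which each pair of antipodes lies on a circle. If $\Sigma$ has a nonempty open relatively compact subset, then it is a spherical building. So is each closed convex subset of $\Sigma$ containing a circle.
\end{thm}

A $1$-dimensional spherical building is either a circle, or its branch points cut it into arcs of a common length $\pi/m$, with $m\geq1$ an integer (see \cite[\S3.7]{KL}). We call these arcs \emph{chambers}. Any two chambers lie on a circle, and each circle consists of $2m$ chambers. Hence the antipodes of a branch point $u$ are branch points. For each such antipode $u'$, every germ at $u$ starts a geodesic from $u$ to $u'$. We call these geodesics \emph{semicircles}.

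\begin{lem}\label{lem:links}
Each link $\Sigma_y$ is a spherical building. If it is not a circle, then its chambers have length at least $2r/d(p,y)$.
\end{lem}

\begin{proof}
We may assume $y\notin D$. The directions from $y$ to $D$ form an open arc $I_y$ of length at least $2r/d(p,y)$. We claim that $I_y$ contains no branch point.

Each $x\in Z$ lies in a flat containing $D$. So the function $q\mapsto d(x,q)^2-d(y,q)^2$ is affine on $D$. Let $x$ tend to $y$ along a geodesic with direction $u$, and divide by $d(x,y)$. In the limit we see that
\[
q\mapsto d(y,q)\cos\angle_y(u,q)
\]
is affine on $D$. Hence $\cos\angle_y(u,\cdot)$ is smooth on $I_y$. If $v\in I_y$ were a branch point, we could choose a realised direction $u$ at a small distance $a>0$ from $v$, reached from $v$ through a third germ. Then $\angle_y(u,v')=a+\angle_y(v,v')$ for $v'\in I_y$ near $v$, which contradicts smoothness. This proves the claim.

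To deal with directions that might not be realised, we pass to the ultrapower $\Sigma$ of $\Sigma_y$, as in \cite{BL}. By the claim, $I_y$ is open and relatively compact in $\Sigma$. A pair of antipodes in $\Sigma$ is represented by realised directions $u_n,v_n$ at distance tending to $\pi$. Each $v_n$ is tangent to a flat. By (T2), we can move $v_n$ in this flat, by an amount tending to $0$, to an antipode of $u_n$. The two directions then come from a segment through $y$, which lies in a flat. So each pair of antipodes in $\Sigma$ lies on a circle. Theorem~\ref{thm:BL} shows that $\Sigma$ and $\Sigma_y$ are buildings. The bound follows from the claim.
\end{proof}

When $\Sigma_y$ is not a circle, we write $\pi/m(y)$ for the length of its chambers.

\begin{lem}\label{lem:realise}
Each circle $S\subset\Sigma_y$ equals $\Sigma_yA$ for some flat $A$. If the direction of $x\neq y$ lies in $S$ and is not a branch point, then we can choose $A$ containing $x$.
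\end{lem}

\begin{proof}
This is clear if $\Sigma_y=S$. Otherwise, the interior of each chamber contains a realised direction, and a flat tangent to it is tangent to the whole chamber. So all directions are realised, and it suffices to prove the second assertion.

Let $v$ be the direction of $x$, and $v'$ its antipode in $S$. Extend $[x,y]$ in the direction $v'$, and let $A$ be a flat containing the extended segment. There are just two germs at $v$, and a geodesic from $v$ to $v'$ is determined by its germ. Hence $\Sigma_yA=S$.
\end{proof}

\begin{lem}\label{lem:tripod}
Let $S_1,S_2,S_3\subset\Sigma_y$ be distinct semicircles with the same endpoints $u,u'$. For $i<j$ let $A_{ij}$ be a flat with $\Sigma_yA_{ij}=S_i\cup S_j$. Then any two of these flats share a closed half-disc centred at $y$, tangent to their common semicircle.
\end{lem}

\begin{proof}
Let $K_i\subset S_i$ consist of the directions at distance at least $\frac14$ from $u$ and $u'$. By Lemma~\ref{lem:overlap}(b), the two flats tangent to $S_i$ share a small sector over $K_i$.

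Take $z\in A_{12}$ with $t=d(y,z)>0$ small. Let $a\in A_{13}\cap A_{23}$ be at distance $10t$ from $y$, in the direction of the midpoint of $S_3$. Extend $[a,z]$ by a segment $[z,z']\subset A_{12}$ of length $10t$. Then $d(a,z')\geq19t$ and $d(y,z')\leq11t$.

The direction of $a$ is perpendicular to $u$ and $u'$. So if the direction of $z'$ were outside $K_1\cup K_2$, we would have
\[
d(a,z')\leq\Big(\sqrt{10^2+11^2}+\tfrac{11}4\Big)t+o(t)<19t .
\]
Therefore $z'$ lies in $A_{13}$ or in $A_{23}$. By convexity, so does $z$. The points of $A_{12}\cap A_{23}$ other than $y$ have directions in $S_2$. Hence $z\in A_{13}$ whenever its direction is interior to $S_1$. Taking the closure gives a half-disc in $A_{12}\cap A_{13}$. The other cases are symmetric.
\end{proof}

A \emph{wall} of a flat $F$ is a line in $F$ whose directions, at each of its points $y$, are branch points of $\Sigma_y$. Walls do not meet $D$.

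\begin{lem}\label{lem:wall}
Let $c\colon\R\to F$ be a line in a flat. If its direction at $c(0)$ is a branch point, then $c$ is a wall.
\end{lem}

\begin{proof}
By symmetry it suffices to consider $c(T)$ with $T>0$. By Lemma~\ref{lem:links}, there is a lower bound $\mu>0$ for the lengths of chambers at the points of $c([0,T])$.

By Lemmas~\ref{lem:realise} and~\ref{lem:tripod}, there are three half-discs with a common diameter $c([-\lambda,\lambda])$, where $0<\lambda\leq T$, any two of which form a Euclidean disc. We take the first two of them in $F$. Choose $0<h<\lambda$ with $\arctan(h/\lambda)<\mu$. Let $x_1,x_2,x_3$ be the points of the three half-discs at distance $h$ from $c(0)$, in the directions perpendicular to $c$. The equality
\begin{equation}\label{eq:pyth}
d(x_3,c(t))^2=h^2+t^2
\end{equation}
holds for $t=\lambda$. Let $t$ be the largest number in $[\lambda,T]$ for which it holds.

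By the flat triangle lemma \cite[II.2.9]{BH}, each right triangle $x_i\,c(0)\,c(t)$ is flat. Since $c(0)$ is the midpoint of $[x_i,x_j]$, the triangle $x_i\,x_j\,c(t)$ has angle at $x_i$ equal to the comparison angle. So it is flat as well. Let $u$ be the direction of $c(0)$ at $c(t)$, and put $\gamma=\arctan(h/t)$. The directions of $x_1,x_2,x_3$ at $c(t)$ are thus at distance $\gamma$ from $u$, and at distance $2\gamma$ from each other. Hence $u$ is a branch point.

It remains to show that $t=T$. As $0<\gamma<\mu$, the direction of $x_3$ is interior to a chamber ending at $u$. So it lies on a semicircle $S_3$ from $u$ to the forward direction of $c$, distinct from the two semicircles $S_1,S_2$ tangent to $F$. By Lemma~\ref{lem:realise}, there is a flat $A$ through $x_3$ and $c(t)$ tangent to $S_1\cup S_3$, and there is a flat tangent to $S_2\cup S_3$. By Lemma~\ref{lem:tripod}, the flat $A$ contains $c([t,t+\eps])$ for small $\eps>0$. This segment makes the angle $\pi-\gamma$ with $[c(t),x_3]$. The law of cosines in $A$ then gives \eqref{eq:pyth} at $t+\eps$. By maximality, $t=T$.
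\end{proof}

Let $\mathcal F$ be the set of flats containing $D$. Since $Z$ is not a flat, $\mathcal F$ has more than one element. In each $F\in\mathcal F$ we identify all directions with directions at $p$, by parallel translation in $F$.

\begin{lem}\label{lem:common}
Let $F,F'\in\mathcal F$ be distinct. Through each boundary point $y$ of $F\cap F'$ in $F$ pass a wall of $F$ and a wall of $F'$ with the same directions in $\Sigma_p$.
\end{lem}

\begin{proof}
The circles $\Sigma_yF$ and $\Sigma_yF'$ both contain the arc $I_y$ of directions to $D$. By Lemma~\ref{lem:overlap}(b), they are distinct. Consider the component of their intersection containing $I_y$. On this arc the two identifications with $\Sigma_p$ agree, and its endpoints are branch points. Apply Lemma~\ref{lem:wall}.
\end{proof}

\begin{lem}\label{lem:angles}
There is $N\geq1$ such that for every $F\in\mathcal F$ the angle between any two walls of $F$ is a multiple of $\pi/N$.
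\end{lem}

\begin{proof}
By Lemma~\ref{lem:wall}, if a wall of $F$ passes through $z$, then the walls through $z$ cut $F$ into $2m(z)$ equal sectors. Hence the reflection of $F$ in a wall $V$ sends each wall not parallel to $V$ to a wall.

We claim that if $m=m(z)\geq7$, then all walls of $F$ pass through $z$. Let $Q$ be the set of points of $F$ where two walls cross at the angle $\pi/m$. It contains $z$. Given $q\in Q$ and a wall $V$, we can choose two such walls through $q$ with neither parallel to $V$. So $Q$ is invariant under the reflection in every wall. In particular, it is invariant under the rotation by $2\pi/m$ about each of its points.

If some wall misses $z$, then $Q$ has two distinct points. Rotating one about the other, and comparing it with its image, multiplies their distance by $2\sin(\pi/m)<1$. Thus $Q$ contains arbitrarily close pairs. Composing opposite rotations about the points of such a pair, we get arbitrarily short nontrivial translations preserving $Q$. Their conjugates by a rotation preserve $Q$ too. So $Q$ is dense in $F$. This is impossible, since walls do not meet $D$, and the claim follows.

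If $m(z)\leq6$ at all crossings of walls in all flats of $\mathcal F$, we take $N=60$. Otherwise, choose $z\in F_0\in\mathcal F$ with $m(z)\geq7$. By the claim, the open sector of $F_0$ at $z$ containing $D$ meets no wall. By Lemma~\ref{lem:common}, it is contained in every $F\in\mathcal F$. Hence every such $F$ contains $z$, and by the claim all its walls pass through $z$. We take $N=m(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By Lemma~\ref{lem:common}, each $F\in\mathcal F$ has a wall. By Lemma~\ref{lem:angles}, the directions of its walls lie in a unique set $\Theta$ of $2N$ equally spaced points of $\Sigma_p$. By Lemma~\ref{lem:common} again, $\Theta$ does not depend on $F$.

Let $g$ be an isometry of $Z$ with $gp\neq p$. Take a flat $F$ through $p$ and $gp$. Both $F$ and $g^{-1}F$ belong to $\mathcal F$. Let $V$ be a wall of $F$, and let $\varphi$ be the angle in $F$ between $V$ and $[p,gp]$. Then $\angle_p(gp,\Theta)$ is the distance from $\varphi$ to $\frac\pi N\Z$. In the flat $g^{-1}F$, the wall $g^{-1}V$ makes the same angle with $[g^{-1}p,p]$. Therefore $\angle_p(g^{-1}p,\Theta)=\angle_p(gp,\Theta)$.
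\end{proof}

\begin{thebibliography}{HIJKW}

\bibitem[BB]{BB} W.~Ballmann and M.~Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES \textbf{82} (1995), 169--209.

\bibitem[BL]{BL} A.~Balser and A.~Lytchak, \emph{Building-like spaces}, J. Math. Kyoto Univ. \textbf{46} (2006); arXiv:math/0410437.

\bibitem[Bas]{Bas} H.~Bass, \emph{Groups of integral representation type}, Pacific J. Math. \textbf{86} (1980), 15--51.

\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CL]{CL} P.-E.~Caprace and A.~Lytchak, \emph{At infinity of finite-dimensional $\CAT(0)$ spaces}, Math. Ann. \textbf{346} (2010), 1--21.

\bibitem[CE]{CE} S.-S.~Chen and P.~Eberlein, \emph{Isometry groups of simply connected manifolds of nonpositive curvature}, Illinois J. Math. \textbf{24} (1980), 73--103.

\bibitem[For]{For} G.~Forni, \emph{Existence of a periodic orbit for billiards in polygons}, arXiv:2606.10102.

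\bibitem[HO]{HO} T.~Haettel and D.~Osajda, \emph{Locally elliptic actions, torsion groups, and nonpositively curved spaces}, arXiv:2110.12431.

\bibitem[HIJKW]{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, \emph{Torsion subgroups and fixed-point rigidity in $\CAT(0)$ geometry}, arXiv:2603.26158.

\bibitem[Ize]{Ize} H.~Izeki, \emph{Isometric group actions with vanishing rate of escape on $\CAT(0)$ spaces}, Geom. Funct. Anal. \textbf{33} (2023); arXiv:2204.00206.

\bibitem[IK]{IK} H.~Izeki and A.~Karlsson, \emph{Torsion groups of subexponential growth cannot act on finite-dimensional $\CAT(0)$-spaces without a fixed point}, arXiv preprint, 2024.

\bibitem[KM]{KM} A.~Karlsson and G.~A.~Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. \textbf{208} (1999), 107--123.

\bibitem[Kle]{Kle} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. \textbf{231} (1999), 409--456.

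\bibitem[KL]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997), 115--197.

\bibitem[Kra]{Kra} L.~Kramer, \emph{Metric properties of Euclidean buildings}, arXiv:1012.2218.

\bibitem[Lee]{Lee} B.~Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, arXiv:0903.0584.

\bibitem[NOP]{NOP} S.~Norin, D.~Osajda and P.~Przytycki, \emph{Torsion groups do not act on $2$-dimensional $\CAT(0)$ complexes}, Duke Math. J. \textbf{171} (2022); arXiv:1902.02457.

\bibitem[PS]{PS} P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ decompositions of $\CAT(0)$-groups}, Geom. Funct. Anal. \textbf{19} (2009), 559--590.

\bibitem[Sch]{Sch} J.~Schillewaert, \emph{A local-to-global fixed point theorem for $\CAT(0)$ spaces with a uniform elliptic gap}, arXiv:2610.41468.

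\bibitem[SST]{SST} J.~Schillewaert, K.~Struyve and A.~Thomas, \emph{Fixed points for group actions on $2$-dimensional affine buildings}, arXiv:2003.00681.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
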